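\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Qb{\overline{\Q}}
\def\Gm{{\mathbb G}_{\rm m}}
\def\Kab{K_{\mathrm{ab}}}
\def\p{{\mathfrak p}}
\def\f{{\mathfrak f}}
\def\fb{{\mathfrak b}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\ov{\overline}
\def\eps{\varepsilon}
\newcommand{\h}{{\operatorname{h}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}

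\begin{document}

\title[Abelian points of bounded height on curves]
{On the number of abelian points of bounded height on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of points of bounded height on a curve of genus at least two over the maximal abelian extension of a number field is bounded uniformly over all curves of a given degree. The bound is also uniform over all further extensions of the field of bounded degree. This gives, unconditionally, a bounded-height form over abelian extensions of the uniformity conjectures of Caporaso, Harris and Mazur and of Pacelli. We also show that over these fields the uniform Bogomolov theorem holds for N\'eron--Tate balls of arbitrary radius.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $\Kab$ be its maximal abelian extension. Points defined over $\Kab$ are called {\it abelian\/}. By the Northcott theorem, a projective space has only finitely many $K$-rational points of bounded height. Over $\Kab$ the roots of unity show that this fails even for the line.

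Ostafe, Sha, Shparlinski and Zannier~\cite{OSSZ} met this difficulty when studying multiplicatively dependent points on a curve in $\Gm^n$. If the curve lies in no translate of a proper algebraic subgroup, these points have bounded height by a theorem of Bombieri, Masser and Zannier~\cite{BMZ}. It is shown in~\cite{OSSZ} that in positive genus only finitely many of them are abelian. The proof uses the multiplicative relation to produce a root of unity. One would like to know what follows from the bound on the height alone.

The published results in this direction are of two kinds. The first concerns points of {\it small\/} height. It includes the lower bounds of Amoroso and Dvornicich~\cite{AD}, Amoroso and Zannier~\cite{AZ}, Baker and Silverman~\cite{BS} and, for dynamical heights, Ferraguti and Pagano~\cite{FP}. The second concerns cyclotomic {\it integers\/} with bounded conjugates, to which Loxton's theorem applies; see Dvornicich and Zannier~\cite{DZ}. Neither kind covers arbitrary points whose height is below a large constant.

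For curves of genus at least two one expects more than finiteness. Caporaso, Harris and Mazur~\cite{CHM} deduced from Lang's conjecture that the number of $K$-rational points is bounded in terms of $K$ and the genus, and Pacelli~\cite{Pac} showed under the same conjecture that only the degree of $K$ matters. Unconditionally, the work of Dimitrov, Gao and Habegger~\cite{DGH}, K\"uhne~\cite{Kuh} and Yuan~\cite{Yua} bounds uniformly the number of algebraic points in a N\'eron--Tate ball of sufficiently small radius.

Here we prove such uniform bounds over $\Kab$ for every bound on the height. In Theorem~\ref{T.main} the number of points is bounded independently of the coefficients of the curve, and independently of the choice of an extension of $\Kab$ of given degree. In Theorem~\ref{T.NT} we obtain the same for N\'eron--Tate balls of any radius.

Our starting point is the Frobenius and inertia congruences of~\cite{AD,AZ}, which as in~\cite{FP} we view as conditions on a tuple of conjugate points. One prime $p$ contributes about $(\log p)/p$ to the height, and following Bombieri and Zannier~\cite{BZ} we wish to sum over many primes. The obstacle is that the tuples then lie on an unknown subvariety of a product of many curves. The main step is a lower bound for heights on this subvariety which depends neither on its dimension nor on its degree. We obtain it from Ikoma's duality theorem~\cite{Iko}, which has been applied to heights of generic points in~\cite{Bal,QY,Sza}, and from the arithmetic Hodge index theorem. The genus enters through the rigidity of the diagonal and of the graph of Frobenius, the latter going back to Raynaud~\cite{Ray} and Buium~\cite{Bui}.

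\section{Main results}

We denote by $\h$ the absolute logarithmic Weil height on $\P^n(\Qb)$. The genus of an irreducible curve is that of its normalisation.

\begin{thm}\label{T.main}
Let $K$ be a number field and let $d,e,H\ge1$. There is a number $N=N(K,d,e,H)$ with the following property. For every field $F$ with $\Kab\subseteq F\subseteq\Qb$ and $[F:\Kab]\le e$, and every irreducible complex curve $C\subseteq\P^n$ of degree at most $d$ and genus at least $2$, we have
$$
\#\{P\in C\cap\P^n(F)~:~\h(P)\le H\}\le N .
$$
\end{thm}

There is also an intrinsic form of this result. For a smooth projective curve over $\Qb$, let $\widehat\h$ be the N\'eron--Tate height on its Jacobian attached to a symmetric theta divisor.

\begin{thm}\label{T.NT}
Let $K$ be a number field, and let $g\ge2$ and $e,R\ge1$. There is a number $N=N(K,g,e,R)$ such that, for every extension $F/\Kab$ of degree at most $e$, every smooth projective geometrically connected curve $C/F$ of genus $g$ and every divisor class $\alpha$ of degree $1$ on $C_{\Qb}$, we have
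$$
\#\{P\in C(F)~:~\widehat\h(P-\alpha)\le R\}\le N .
$$
\end{thm}

Combining Theorem~\ref{T.main} with the height bound of~\cite[Theorem~1]{BMZ}, we obtain a uniform complement to~\cite{OSSZ}.

\begin{cor}
Let $C\subseteq\Gm^n$ be an irreducible curve over $\Qb$ of genus at least $2$ which lies in no translate of a proper algebraic subgroup. Then the number of multiplicatively dependent points of $C$ with coordinates in a finite extension $F$ of $\Kab$ is bounded in terms of $C$, $K$ and $[F:\Kab]$.
\end{cor}

Uniformity in $F$ also gives information of Hilbert irreducibility type. In the next statement the points have bounded height and bounded degree over $\Kab$, so Theorem~\ref{T.main} applies to each field $\Kab(P_i)$.

\begin{cor}\label{C.div}
Let $t$ be a non-constant rational function on a smooth projective curve $C/K$ of genus at least $2$, and let $H\ge1$. There is $c>0$ such that, for any distinct points $P_1,\ldots,P_m\in C(\Qb)$ with $t(P_i)\in\Kab$ and $\h(t(P_i))\le H$, at least $cm$ of the fields $\Kab(P_i)$ are distinct.
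\end{cor}

\begin{example}
Let $f\in K[x]$ be squarefree of degree at least $5$. As $\xi$ runs over the elements of $\Kab$ of height at most $H$, the value $f(\xi)$ falls into each class of $\Kab^*$ modulo squares a bounded number of times, independently of the class.
\end{example}

\begin{rem}[\textit{The curves form infinite families}]
Over a number field, only finitely many curves of degree $d$ contain more than $d^2$ points of height at most $H$. Over $\Kab$ no such reduction to finitely many curves is available. For instance, every translate of a curve in $\Gm^2$ by a torsion point has as many abelian points of a given height as the curve itself, and there is a smooth quartic through any $14$ sufficiently general torsion points of $\Gm^2$.
\end{rem}

\begin{rem}[\textit{Necessity of the hypotheses}]
Roots of unity and torsion points of elliptic curves with complex multiplication exclude genus $0$ and genus $1$. The field $F$ must be the same for all the points counted: the preimages of the roots of unity under a map $C\to\P^1$ have bounded height and bounded degree over $\Kab$. For hyperelliptic $C$, the same points show that $\Kab$ cannot be replaced with the maximal metabelian extension of $K$.
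\end{rem}

\section{Proofs}

\subsection{Notation}
We write $a\ll b$ or $a=O(b)$ if $|a|\le cb$ for a constant $c$. Valuations $v$ of $\Qb$ above $p$ are normalised by $v(p)=1$. For $x,y\in\P^n(\Qb)$, with coordinates scaled to have minimal valuation $0$, put
$$
\delta_v(x,y)=\min_{i,j}v(x_iy_j-x_jy_i).
$$
Then $\delta_v(x,z)\ge\min\{\delta_v(x,y),\delta_v(y,z)\}$. We write $x^{(p)}$ for the point with coordinates $x_i^p$. Products of projective spaces carry the Segre embedding.

We use the following standard fact: if $Z\subseteq\P^a\times\P^b$ is constructible over $\Qb$ and has finite fibres over $\P^a$, then
\begin{equation}\label{E.fun}
\h(y)\ll_Z \h(x)+1,\qquad (x,y)\in Z(\Qb).
\end{equation}

\subsection{Auxiliary results}
Let $\cV$ be a normal projective arithmetic variety of dimension $m+1\ge2$. We use nef, big and pseudo-effective arithmetic $\mathbb R$-divisors as in~\cite{Iko}. The product of $m$ nef divisors with a nef or effective one is non-negative. The sum of a big and a pseudo-effective divisor is big, and a nef divisor with positive self-intersection is big. A product written without bars is taken on the generic fibre. We need four results.

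\begin{itemize}
\item[(A)] (Ikoma~\cite[Theorem~6.4]{Iko}.) An arithmetic divisor $\ov D$ is pseudo-effective if $\ov D\cdot\ov M^{m}\ge0$ for every nef $\ov M$ on every normalised blow-up of $\cV$.

\item[(B)] (The arithmetic Hodge index theorem~\cite{Mor,YZ}, in the form of~\cite[Theorem~2.7]{Iko}.) If $\ov M$ is nef, $M$ is big on the generic fibre, $\ov D$ is a difference of nef divisors and $D\cdot M^{m-1}=0$, then $\ov D^2\cdot\ov M^{m-1}\le0$.

\item[(C)] (Waldschmidt~\cite{Wal}.) If a non-zero polynomial of degree $D$ vanishes to order at least $t\ge1$ at every point of a finite set in $\C^m$, then this set lies on a hypersurface of degree at most $mD/t$.

\item[(D)] (Yuan~\cite[Theorem~1.1]{Yua}.) For $g\ge2$ there are $c_1,c_2>0$ such that, for every smooth projective curve $C/\Qb$ of genus $g$ and every class $\alpha$ of degree $1$, at most $c_2$ points $P\in C(\Qb)$ satisfy
$$
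\widehat\h(P-\alpha)\le c_1\bigl(\max\{\h_{\rm Fal}(C),1\}+\widehat\h((2g-2)\alpha-\omega_C)\bigr).
$$
Here $\h_{\rm Fal}$ is the stable Faltings height.
\end{itemize}

\subsection{Reduction to the universal curve}
Let $U\subseteq\A^s$ be a smooth closed subvariety over $\Q$. Let $X\subseteq U\times\P^r$ be a smooth projective family of geometrically connected curves $X_b$ of genus $g\ge2$. We call $X$ {\it admissible\/} if the Kodaira--Spencer map $T_bU\to H^1(X_b,T_{X_b})$ is injective for every $b$. Heights on $X$ are taken in the embedding $X\subseteq\P^s\times\P^r\subseteq\P^n$.

\begin{prop}\label{P.core}
Let $X$ be admissible. For every $b\in U(\Qb)$ and every extension $F/\Kab$ of degree at most $e$, the number of points $P\in X(F)$ above $b$ with $\h(P)\le H$ is bounded in terms of $X$, $K$, $e$ and $H$.
\end{prop}

We first deduce the theorems. Curves of genus $g$ with a basis of the $3$-torsion of the Jacobian have a fine moduli space, which is smooth and quasi-projective over $\Q$. Its Kodaira--Spencer map is bijective. Hence the universal curve is covered by finitely many admissible families, which we fix. A curve over $F$ acquires such a basis over an extension $F'$ of degree bounded in terms of $g$, and it then becomes a fibre $X_b$ over $F'$. So in both theorems it suffices to show that, if there are many points to be counted, then all but boundedly many of them have bounded height in $X$.

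\begin{proof}[Proof of Theorem~\ref{T.main}]
The linear span of $C$ has dimension at most $d$, so after a coordinate projection we may assume that $n\le d$. The genus and the number of singular points of $C$ are at most $d^2$. Suppose that $C$ contains a tuple $\mathbf x$ of $d^2+1$ distinct points of $\P^n(F)$ of height at most $H$. By B\'ezout's theorem, a form of degree $d$ vanishes on $C$ if and only if it vanishes on $\mathbf x$, and these forms cut out $C$. Thus $C$ is determined by $\mathbf x$ and is defined over $F$.

Consider all triples $(\mathbf x,P,P')$ in which $\mathbf x$ consists of $d^2+1$ distinct points on an irreducible curve of degree at most $d$ and genus $g$, the point $P$ is a smooth point of that curve, and $P'\in X$ corresponds to $P$ under an isomorphism of the normalisation with a fibre of $X$. These triples form a constructible set, and $(\mathbf x,P)$ leaves finitely many choices for $P'$. Now~\eqref{E.fun} bounds $\h(P')$.
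\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.NT}]
If there are more than $c_2$ points, then (D) bounds $\h_{\rm Fal}(C)$ and $\widehat\h((2g-2)\alpha-\omega_C)$ in terms of $g$ and $R$. Hence $\widehat\h((2g-2)P-\omega_C)$ is bounded for each of our points. Faltings' comparison~\cite{Fal} bounds the height of the moduli point of the Jacobian. Since the Torelli map has finite fibres, $\h(b)$ is bounded by~\eqref{E.fun}. On the relative Jacobian of $X$, the height $\widehat\h$ differs from a Weil height by $O(\h(b)+1)$; see~\cite[Theorem~A]{Sil}. Finally, the map $P\mapsto(2g-2)P-\omega_C$ is finite, so~\eqref{E.fun} bounds $\h(P)$.
\end{proof}

\subsection{The diagonal and the graph of Frobenius}
From now on $X$ is admissible. Let $\cX$ be its closure in $\P^s_\Z\times\P^r_\Z$. Put $A=\cO(1,1)$ and $\Lambda=\cO(1,0)$, and let $b_0$ be the section of $\Lambda$ defining the hyperplane at infinity of $\A^s$. For $P\in X(\Qb)$ above $(b_1,\ldots,b_s)$, the valuation of $b_0$ at $P$ is
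$$
\beta_v(P)=\max\{0,-v(b_1),\ldots,-v(b_s)\}.
$$
Let $\cI$ be the ideal of the diagonal in $\cX\times\cX$. It is generated by the forms $x_iy_j-x_jy_i$.

\begin{lem}\label{L.diag}
There are positive integers $k,l,c,N_0$ and an ideal $\cB$ with $\cI^{k+1}\subseteq\cB\subseteq\cI^k$ such that $(\cB/\cI^{k+1})\otimes A^{-1}\otimes\Lambda^l$ is globally generated on $\cX$, and $\cI^k/\cB$ is annihilated by $N_0b_0^c$.
\end{lem}

\begin{proof}
On a fibre $C$, the bundle $\Omega_X|_C$ is an extension of $\omega_C$ by a trivial bundle. Suppose that it has a non-zero quotient bundle $G$ with $\deg G\le0$. The image $G'$ of the trivial bundle has non-negative degree. The sheaf $G/G'$ is a quotient of $\omega_C$, so it has positive degree unless it is zero. Thus $G=G'$ is globally generated of degree $0$, and hence trivial. This gives a non-zero section of $T_X|_C$, which is impossible because $H^0(C,T_C)=0$ and the Kodaira--Spencer map is injective. So all non-zero quotient bundles have positive degree, and $\Omega_X|_C$ is ample by Hartshorne's criterion~\cite{Har}.

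As $U$ is affine, $\Sym^k\Omega_X\otimes A^{-1}$ is therefore generated on $X$ by finitely many sections, for some $k$. After multiplication by a positive integer and by a power $b_0^l$, they extend to sections of $(\cI^k/\cI^{k+1})\otimes A^{-1}\otimes\Lambda^l$ on $\cX$. The subsheaf they generate defines $\cB$. The coherent sheaf $\cI^k/\cB$ vanishes on $X$, which gives the last assertion.
\end{proof}

The next lemma is a quantitative form of the fact that Frobenius does not lift in genus at least two; compare~\cite{Ray,Bui}.

\begin{lem}\label{L.frob}
Let $O$ be the ring of integers of a finite extension of $\Q_p$. Let $\cC\subseteq\P^n_O$ be a smooth projective curve of genus $g\ge2$ defined over the maximal unramified subring, and let $\cC'$ be its Frobenius conjugate. Let $\cJ$ be the ideal on $\cC\times_O\cC'$ generated by $p$ and the forms $x_i^py_j-x_j^py_i$. Let $\cE$ be the restriction of $\cJ/\cJ^2$ to the geometric special fibre $C_0$ of $\cC$. Then, for every morphism $\psi$ from a smooth projective curve to $C_0$, every invertible quotient of $\psi^*\cE$ has degree at least $(p-1)\deg\psi$.
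\end{lem}

\begin{proof}
The ideal $\cJ$ defines the graph of $x\mapsto x^{(p)}$ modulo $p$, which we identify with $\cC\otimes O/p$. Locally, some ratio $t$ of two coordinates is \'etale on $\cC$. If $t'$ is the same ratio on $\cC'$, then $\cJ$ is generated by the regular sequence $p$, $z=t'-t^p$. So $\cE$ has local basis $[p],[z]$ and is an extension
$$
0\to\cO\cdot[p]\to\cE\to\omega_{C_0}^{\otimes p}\to0 .
$$

Derivations of the first factor preserve $\cJ$. They induce a connection on $\cE$ with $\nabla[p]=0$ and $\nabla[z]=-t^{p-1}[p]\,dt$. A horizontal line other than $\cO\cdot[p]$ would be spanned by $[z]+u[p]$ with $du=t^{p-1}dt$, and this equation has no solution in characteristic $p$. Hence a line subbundle $L$ of positive degree is not horizontal. The induced map $L\to(\cE/L)\otimes\omega_{C_0}$ is then non-zero, so that $\deg L-\deg(\cE/L)\le2g-2$.

If $\cE$ is semistable but some Frobenius pull-back is not, let the $j$-th pull-back be the first unstable one. By Cartier descent its destabilising line is not horizontal for the canonical connection, so the same inequality holds for it.

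Thus there are two possibilities. In the first, all Frobenius pull-backs of $\cE$ are semistable. Then $\psi^*\cE$ is semistable of slope $p(g-1)\deg\psi$. In the second, for some $j\ge0$ the $j$-th pull-back is an extension of two line bundles, each of degree at least
$$
(p^{j+1}-1)(g-1)\ge p^j(p-1).
$$
The assertion follows in both cases, in the second after pulling the quotient back $j$ times by Frobenius.
\end{proof}

\subsection{Congruences}
For a point $x$ of a projective space, let $[x]$ be its orbit under $\Gal(\Qb/\Kab)$. The group $\Gal(\Kab/K)$ permutes these orbits. The stabiliser of $[x]$ has as fixed field a finite abelian extension $K[x]$ of $K$.

Let $\p$ be a prime of $K$ with $K_\p=\Q_p$ and $p$ odd. Let $\f_\p(x)$ be the exponent of $\p$ in the conductor of $K[x]/K$. We fix elements $\tau_{\p,f}\in\Gal(\Kab/K)$ for $f\ge0$. The element $\tau_{\p,0}$ is a Frobenius element at $\p$. For $f\ge1$, the element $\tau_{\p,f}$ is the image under local reciprocity of a unit generating $U^{f-1}/U^f$, where $U^0=\Z_p^*$ and $U^f=1+p^f\Z_p$. Thus, for $f\ge1$, it fixes $[x]$ if $\f_\p(x)<f$ and moves $[x]$ if $\f_\p(x)=f$.

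The following lemma extends the inertia congruence of~\cite{AD,AZ} to orbits.

\begin{lem}\label{L.in}
Suppose that $\#[x]\le e$, $f\ge1$ and $\f_\p(x)\le f$. Then for every $v\mid\p$ there is $y\in\tau_{\p,f}[x]$ with $\delta_v(x,y)\ge1/(ep)$.
\end{lem}

\begin{proof}
Write $\tau=\tau_{\p,f}$. The completion of $K[x]$ at $v$ lies in an unramified extension of $\Q_p(\zeta)$, where $\zeta$ has order $p^f$, and $\tau\zeta/\zeta$ is a $p$-th root of unity. Hence $v(\tau\xi-\xi)\ge1/(p-1)$ for every $v$-integral $\xi\in K[x]$.

Scale all coordinates to have minimal valuation $0$. By Gauss's lemma, the form $\prod_{x'\in[x]}\langle u,x'\rangle$ in the variables $u$ is a unit multiple of a form $\Phi$ over $K[x]$. Moreover, $\tau\Phi$ is a unit multiple of $\prod_{y\in\tau[x]}\langle u,y\rangle$. Restrict to the hyperplane $\langle u,x\rangle=0$. There $\Phi$ vanishes, so $\tau\Phi$ has Gauss valuation at least $1/(p-1)$. The factor $\langle u,y\rangle$ has Gauss valuation $\delta_v(x,y)$ on this hyperplane, and there are at most $e$ factors.
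\end{proof}

Let $S$ be a finite set of such primes $\p$, with distinct residue characteristics, and put
$$
w(S)=\sum_{\p\in S}\frac{\log p}{p}.
$$
By the Chebotarev theorem $w(S)$ can be arbitrarily large, even if finitely many primes are excluded. Let $dv$ be the Galois invariant probability measure on the valuations of $\Qb$ above $\p$. For $x\ne y$ and $P\in X(\Qb)$, the product formula and the definition of the height give
\begin{equation}\label{E.liou}
\begin{split}
\sum_{\p\in S}\log p\int_{v\mid\p}\delta_v(x,y)\,dv&\ll\h(x)+\h(y)+1,\\
\sum_{\p\in S}\log p\int_{v\mid\p}\beta_v(P)\,dv&\ll\h(P),
\end{split}
\end{equation}
with constants depending only on $K$.

\subsection{Proof of Proposition~\ref{P.core}}
The proof has four steps. In {\it Step~(I)} we attach to each point a tuple of conjugates, so that all the tuples lie on one product of curves and satisfy the same congruences. In {\it Step~(II)} we show that on any subvariety of this product each congruence fails on a positive proportion of the special fibre. In {\it Step~(III)} we add up these local contributions and obtain a small section. In {\it Step~(IV)} we use it to place the tuples on a hypersurface of bounded degree.

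Let $\cP$ be any finite set of points as in the proposition. We use only primes $p\nmid N_0$ so large that $\cX\cap\{b_0\ne0\}$ is, over $\Z_p$, a smooth family of curves over the closure of $U$. The set $S$ is chosen in {\it Step~(III)} in terms of $X,K,e,H$. Until then, {\it implied constants depend only on $X,K,e,H$, and not on $S$}. We are free to replace $\cP$ with a subset whose proportion is bounded below in terms of $e$ and $S$.

\medskip
{\it Step~(I)}: Constructing the tuples.

There are at most $2^e$ fields between $\Kab$ and $F$. So we may assume that every point of $\cP$ generates $F$ over $\Kab$, and that $[F:\Kab]=e$.

Write $Q\preceq P$ if the primes $\p\in S$ with $\f_\p(Q)\le\f_\p(P)$ have weight at least $w(S)/2$. Any two points are comparable, so some $Q\in\cP$ satisfies $Q\preceq P$ for at least half of the points $P$. We fix this $Q$ and keep only these $P$.

Suppose that $\f_\p(Q)\le\f_\p(P)<f=\f_\p(Q,P)$. Then $\tau_{\p,f}$ fixes $[Q]$ and $[P]$ but moves $[Q,P]$. By Lemma~\ref{L.in}, for every $v\mid\p$ there is a pair in $[Q]\times[P]$, different from $(Q,P)$, whose $\delta_v$-proximity to $(Q,P)$ is at least $1/(ep)$. By~\eqref{E.liou} such primes have weight $O(1)$. Hence there is $T\subseteq S$ with $w(T)\ge w(S)/2-O(1)$ and
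\begin{equation}\label{E.cond}
\f_\p(Q)\le\f_\p(P)=\f_\p(Q,P),\qquad\p\in T .
\end{equation}
By the pigeonhole principle we may assume that $T$ does not depend on $P$, and that neither does the set of $\p\in T$ with $\f_\p(Q)=\f_\p(P)$. We call $\p\in T$ {\it unramified\/} if $\f_\p(P)=0$, and {\it ramified\/} otherwise. This too is independent of $P$.

For $\eps\in\{0,1\}^T$ put
$$
\tau_P^\eps=\prod_{\p\in T}\tau_{\p,\f_\p(P)}^{\eps_\p}.
$$
By our choices, the orbit $\tau_P^\eps[Q]$ does not depend on $P$. Let $I=\{0,1\}^T\times\{1,\ldots,e\}$, and enumerate this orbit as $Q_a$, where $a$ runs over the elements of $I$ above $\eps$. Let $C_a$ be the fibre of $X$ through $Q_a$. Since $Q$ generates $F$, there is a unique $P_a\in C_a$ with $(Q_a,P_a)\in\tau_P^\eps[Q,P]$. Put
$$
Y=\{(P_a)_{a\in I}~:~P\in\cP\}\subseteq\prod_{a\in I}C_a .
$$
We have $\h(P_a)\le H$. Each map $P\mapsto P_a$ is injective: by~\eqref{E.cond} the pair $(Q_a,P_a)$ determines $\tau^\eps_P$, hence $[Q,P]$, and hence $P$.

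An {\it edge at $\p$\/} is a pair $\eps,\eps'$ differing only in that $\eps_\p=0$ and $\eps'_\p=1$. Put $\eta=1/(2ec)$, with $c$ as in Lemma~\ref{L.diag}. We call $v\mid\p$ {\it good\/} for the edge if
$$
\beta_v(Q_i)<\eta/p\qquad\text{and}\qquad\delta_v(Q_i,Q_{i'})<\eta/p
$$
for all $i$ above $\eps$ or $\eps'$, and all $i'\ne i$ above the same end as $i$. Let $v$ be good and let $a=(\eps,1)$. We claim that there is an index $a'$ above $\eps'$ such that, for all $P\in\cP$,
\begin{equation}\label{E.link}
\begin{cases}
\delta_v(P_a,P_{a'})\ge1/(ep)\ \text{ and }\ P_a\ne P_{a'},&\text{if $\p$ is ramified},\\
\delta_v(P_a^{(p)},P_{a'})\ge1,&\text{if $\p$ is unramified}.
\end{cases}
\end{equation}

In the ramified case, apply Lemma~\ref{L.in} to $(Q_a,P_a)$. The resulting index satisfies $\delta_v(Q_a,Q_{a'})\ge1/(ep)$. As $v$ is good, this condition determines $a'$, which is therefore independent of $P$. Also $P_a\ne P_{a'}$, because $\tau_{\p,\f_\p(P)}$ moves $[P_a]$.

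In the unramified case, the inertia group at $v$ permutes $\tau_P^\eps[Q,P]$. The points $Q_i$ above $\eps$ have distinct reductions, so it fixes $(Q_a,P_a)$. A Frobenius element at $v$ then carries this pair to a pair $(Q_{a'},P_{a'})$ satisfying~\eqref{E.link}, and $a'$ is determined by $\delta_v(Q_a^{(p)},Q_{a'})\ge1$. Moreover $\beta_v(Q_a)$ is an integer, so it is $0$. Thus the closures of $C_a$ and $C_{a'}$ at $v$ are as in Lemma~\ref{L.frob}.

Let $K'\supseteq K$ be any number field over which all $Q_a$ are defined. Whether $v$ is good, and the index $a'$, depend only on the place of $K'$ below $v$. We call the triples $(a,a',v)$ so obtained, with $v$ a place of $K'$, the {\it links}. Each index belongs to at most one link at a given place. Put $n_v=[K'_v:\Q_v]/[K':\Q]$. By~\eqref{E.liou}, at each vertex $\eps$ the proportions $\lambda_\p$ of valuations violating the conditions for goodness satisfy $\sum_\p\lambda_\p(\log p)/p\ll1$. There are $2^{\#T-1}$ edges at each prime, so
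\begin{equation}\label{E.weight}
\sum_{\text{links}}n_v\frac{\log p}{p}\ge\frac{2^{\#T-2}}{[K:\Q]}\bigl(w(S)-O(1)\bigr).
\end{equation}

\medskip
{\it Step~(II)}: The local inequality.

Let $V\subseteq\prod C_a$ be an irreducible subvariety over $\Qb$ of dimension $m\ge1$ which contains at least two points of $Y$. By {\it Step~(I)}, each projection $\rho_a:V\to C_a\subseteq X$ is non-constant, and $\rho_a\ne\rho_{a'}$ for each ramified link. We take $K'$ so large that $V$ is defined over it.

Choose a normal projective arithmetic variety $\cV$ over the integers of $K'$, with smooth generic fibre birational to $V$, on which the $\rho_a$ extend to morphisms to $\cX$. Put $A_a=\rho_a^*A$. For a link $(a,a',v)$, we pull the ideals $\cI,\cB$ or $\cJ$ back to $\cV$ by $(\rho_a,\rho_{a'})$ and set
$$
\begin{array}{llll}
q=1,&\fb=\cB\cO_\cV,&\mathfrak a=(p)+\cI^{ep}\cO_\cV&\text{in the ramified case},\\
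q=p,&\fb=\cJ\cO_\cV,&\mathfrak a=\cJ\cO_\cV&\text{in the unramified case}.
\end{array}
$$
The ideals $\mathfrak a$ and $\cJ\cO_\cV$ are defined in this way near the fibre at $v$, and are trivial elsewhere. All the ideals pulled back are non-zero. After blowing up, we may assume that they and the ideals $\mathfrak a$ are invertible for all links.

Let $W$ be the effective Cartier divisor in the fibre at $v$ defined by the ideal $p\,\mathfrak a^{-1}$. For a component $E$ of this fibre, let $v_E$ be its valuation, with $v_E(p)=1$, and put
$$
\varphi(E)=1-v_E(\mathfrak a)\in[0,1].
$$

Let $\ov M$ be a nef arithmetic divisor on $\cV$ with $M$ ample on the generic fibre. To a line bundle $\cL$ on $\cV$ we attach the signed measure
$$
\mu_\cL(E)=m_E\,(\cL\cdot M^{m-1}\cdot E)
$$
on the set of components at $v$. Here $m_E$ is the multiplicity of $E$, and the degree is taken over the residue field. Its total mass is the degree $\cL\cdot M^{m-1}$ on the generic fibre. We have $\mu_\cL(E)\ge0$ if $\cL|_E$ is nef or has a non-zero section. Write $\mu_a=\mu_{A_a}$ and $d_a=A_a\cdot M^{m-1}>0$.

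We say that the link is {\it assigned\/} to $a^*=a$ if $qd_a\ge d_{a'}$, and to $a^*=a'$ otherwise. We claim that there is $\theta\in(0,1]$, depending only on $X$, such that
\begin{equation}\label{E.local}
\int\varphi\,d\mu_{a^*}\ge\theta d_{a^*}
\qquad\text{and}\qquad
\int\varphi\,d\mu_{\cO(W)}\ge-2ep\,d_{a^*}.
\end{equation}

For the second inequality, put $\cL=ep(A_a+A_{a'})$ in the ramified case and $\cL=pA_a+A_{a'}$ in the unramified case. Near the fibre at $v$ we have $\cO(W)\cong\mathfrak a$, and $\mathfrak a\otimes\cL$ is globally generated. Hence $\mu_{\cO(W)}\ge-\mu_\cL$. It remains to note that $0\le\varphi\le1$, and that $\mu_\cL$ is a positive measure of mass at most $2ep\,d_{a^*}$.

For the first inequality, let $\cG$ be the set of components $E$ with
$$
v_E(\cB)<(k+1)v_E(\cI)\qquad\text{or}\qquad v_E(\cJ)>0,
$$
in the ramified and the unramified case respectively. We establish three properties.

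(i) {\it Outside $\cG$ we have $\varphi\ge1/2$.} In the unramified case $\varphi=1$ there. In the ramified case, Lemma~\ref{L.diag} gives
$$
(k+1)v_E(\cI)\le v_E(\cB)\le kv_E(\cI)+c\beta_v(Q_a).
$$
Hence $v_E(\cI)\le c\eta/p=1/(2ep)$, and so $v_E(\mathfrak a)\le1/2$.

(ii) {\it Outside $\cG$ we have $\mu_\fb\ge-(k+1)(q\mu_a+\mu_{a'})$.} Indeed, at the generic point of $E$ the ideal $\fb$ is generated by $\cI^{k+1}$, respectively by $\cJ$. These ideals are generated by forms of bidegree $(k+1,k+1)$, respectively $(p,1)$. So the corresponding twist of $\fb|_E$ has a non-zero section.

(iii) {\it On $\cG$ we have $\mu_{a'}=q\mu_a$ and $\mu_\fb\ge\kappa q\mu_a$, where $\kappa>0$ depends only on $X$.} A component $E\in\cG$ maps into the diagonal, respectively into the graph of Frobenius, which gives the equality. In the ramified case, the surjection from the pull-back of $\cB$ to the line bundle $\fb|_E$ kills $\cI^{k+1}$, by the definition of $\cG$. The pull-back of $\Lambda$ is trivial on $E$, because $\rho_a(V)$ lies in one fibre of $X$. So $(\fb\otimes A_a^{-1})|_E$ is globally generated by Lemma~\ref{L.diag}, and $\mu_\fb(E)\ge\mu_a(E)$. In the unramified case, $\fb|_E$ is a quotient of the pull-back of $\cE$. By Lemma~\ref{L.frob}, the class $\fb-\frac{p-1}{\deg C_a}A_a$ is nef on $E$. This proves (iii).

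Let $\nu=q\mu_a$ if $a^*=a$, and $\nu=\mu_{a'}$ otherwise. The measures $q\mu_a$ and $\mu_{a'}$ agree on $\cG$, and $\nu$ is the one of larger total mass. So their sum gives the complement $\cG'$ of $\cG$ mass at most $2\nu(\cG')$. Since $\fb$ is a non-zero ideal, the total mass of $\mu_\fb$ is at most $0$. By (ii) and (iii),
$$
\kappa\,\nu(\cG)\le2(k+1)\,\nu(\cG').
$$
Thus $\cG'$ carries a proportion at least $\kappa/(\kappa+2k+2)$ of $\mu_{a^*}$. Together with (i), this proves~\eqref{E.local}.

\medskip
{\it Step~(III)}: Producing a small section.

Give $A_a$ the Fubini--Study metric, so that $\ov A_a$ is nef. Regard each $W$ as an arithmetic divisor with Green function $0$. We divide arithmetic intersection numbers by $[K':\Q]$. A real number $\lambda$ also denotes the trivial bundle with the norm $\|1\|=\exp(-\lambda)$ at the infinite places. Put
$$
\ov N=\sum_{a\in I}\ov A_a+\sum_{\text{links}}\frac1pW,
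\qquad
\ell(\ov D)=\frac{\ov D\cdot\ov M^m}{M^m}.
$$
Let $t=\theta/(2e)$, and for $a\in I$ define
$$
\ov D_a=\ov A_a+t\sum_{\text{links assigned to }a}\frac1pW .
$$
Apply (B) to $\ov D_a-(d_a/M^m)\ov M$. As $\ov M^{m+1}\ge0$, we obtain
$$
2d_a\,\ell(\ov D_a)\ge\ov D_a^2\cdot\ov M^{m-1}.
$$
The links assigned to $a$ lie over distinct places, so their divisors are disjoint. Also $\ov A_a^2\cdot\ov M^{m-1}\ge0$. Summing over these links and using~\eqref{E.local}, we find
\begin{align*}
\ov D_a^2\cdot\ov M^{m-1}
&\ge\sum n_v\log p\left(\frac{2t}{p}\int\varphi\,d\mu_a+\frac{t^2}{p^2}\int\varphi\,d\mu_{\cO(W)}\right)\\
&\ge d_a\,\frac{\theta^2}{2e}\sum n_v\frac{\log p}{p}.
\end{align*}
The unknown degree $d_a$ cancels. Since $\ell(W)\ge0$ and $t\le1$, summation over $a$ gives
\begin{equation}\label{E.ell}
\ell(\ov N)\ge\sum_{a\in I}\ell(\ov D_a)\ge\frac{\theta^2}{4e}\sum_{\text{links}}n_v\frac{\log p}{p}.
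\end{equation}
The assignment of links depends on $\ov M$, but $\ov N$ and the right-hand side do not.

Put $H'=H+\frac12\log(n+1)$ and $\Theta=2H'\,\#I+2$. Since $\#I=e2^{\#T}$, the estimate~\eqref{E.weight} allows us to {\it fix $S$, in terms of $X,K,e,H$ only}, so that the right-hand side of~\eqref{E.ell} is at least $\Theta+1$. Then
$$
(\ov N-\Theta-1)\cdot\ov M^m\ge0 .
$$
The same argument applies on any normal blow-up of $\cV$ with smooth generic fibre. By adding a small ample divisor and passing to the limit, we may drop the assumption that $M$ is ample. Hence $\ov N-\Theta-1$ is pseudo-effective by (A).

The divisor $\sum\ov A_a+1$ is nef with positive self-intersection, so $\ov N+\sum\ov A_a-\Theta$ is big. Therefore, for some integer $j\ge1$, there is a non-zero integral section $\sigma$ of
\begin{equation}\label{E.sec}
2j\sum_{a\in I}A_a+\sum_{\text{links}}\frac jpW
\end{equation}
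whose norm is at most $\exp(-j\Theta)$ at every infinite place. We have no control over $j$.

\medskip
{\it Step~(IV)}: Bounding the number of points.

Now $S$ is fixed, so $\#I\ll1$. We prove the following assertion, in which degrees refer to the Segre embedding.

\begin{quote}
{\it For every $D$ there is $D'$, depending only on $D,X,K,e,H$, such that for every irreducible $V\subseteq\prod C_a$ of positive dimension and degree at most $D$, the set $Y\cap V$ lies on a hypersurface of degree at most $D'$ which does not contain $V$.}
\end{quote}

The variety $\prod C_a$ has bounded dimension and degree. So the assertion and B\'ezout's theorem bound $\#Y=\#\cP$ by induction on the dimension, and this gives the proposition. In the rest of the proof, implied constants may depend on $D$. We may assume that $V$ contains two points of $Y$, so that $\sigma$ exists. We may discard the points lying on boundedly many hypersurfaces of bounded degree not containing $V$.

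For each $a$ choose a homogeneous coordinate $x_{a,0}$ which does not vanish identically on $C_a$, and discard the points where one of them vanishes. Let $x_a$ be the vector of the resulting affine coordinates. Among all these coordinates, choose a transcendence basis $z=(z_1,\ldots,z_m)$ on $V$. Each other coordinate $u_i$ satisfies on $V$ an irreducible equation $G_i(z,u_i)=0$ of degree at most $D$.

We may assume that every polynomial of degree at most $D$ vanishing at the remaining points of $Y\cap V$ vanishes on $V$, since otherwise we are done. Then $G_i$ is, up to a scalar, the only polynomial in $(z,u_i)$ of degree at most $\deg G_i$ vanishing at these points. By Cramer's rule we may take its coefficients to have height $O(1)$. Now discard also the points where some $\partial G_i/\partial u_i$ vanishes.

Let $y$ be one of the points left. Then $V$ is smooth at $y$, and $z$ is \'etale there. In what follows $v$ runs over the places of a sufficiently large number field, with the normalised local degrees $n_v$. Put
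$$
\gamma_v=
\begin{cases}
1/(2n\,\#I)&\text{if $v$ is infinite},\\
1/p&\text{if $v$ lies above a prime of $S$},\\
1&\text{otherwise}.
\end{cases}
$$
Expand $G_i$ at $y$ and divide by $(\partial G_i/\partial u_i)(y)$. The coefficients obtained have height $O(1)$. Let $B_v$ be the maximum of $1$ and their $v$-adic absolute values. By the contraction principle, the $u_i$ are analytic functions of $z$ on the open polydisc about $z(y)$ of radius
$$
r_v=\bigl(\gamma_v/(c_vB_v)\bigr)^2,
$$
and on this polydisc every coordinate differs from its value at $y$ by at most $\gamma_v$. Here $c_v=1$ at finite places and $1\le c_v\ll1$ at infinite ones. In particular,
\begin{equation}\label{E.rad}
\sum_vn_v\log(1/r_v)\ll1 .
\end{equation}

Write $\sigma=\psi\prod_ax_{a,0}^{2j}$, where $\psi$ is a rational function on $V$, regular at $y$. By the choice of $\gamma_v$, the congruences in~\eqref{E.link} hold on the whole polydisc. They say that $\mathfrak a$ has valuation $1$ there, so the divisors $W$ in~\eqref{E.sec} contribute nothing to the norm of $\sigma$. Hence on the polydisc
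$$
|\psi|_v\le\prod_a\|(1,x_a(y))\|_v^{2j}
$$
at finite places, with the maximum norm. At infinite places the same holds with the Euclidean norm and an additional factor $\exp(j-j\Theta)$.

Let $o$ be the order of vanishing of $\psi$ at $y$. Apply Cauchy's inequality at every place to a non-zero Taylor coefficient of order $o$ in the variables $z$. The product formula gives
$$
0\le o\sum_vn_v\log(1/r_v)+2jH'\,\#I+j-j\Theta
=o\sum_vn_v\log(1/r_v)-j .
$$
By~\eqref{E.rad} we conclude that $o\gg j$.

The divisor of $\sigma$ on $V$ has degree at most $2jD$. Push forward by $z$ those of its components which pass through the remaining points $y$. Since $z$ is \'etale at these points, we obtain a non-zero polynomial on $\A^m$ of degree at most $2jD$ which vanishes to order $\gg j$ at every $z(y)$. By (C), all the $z(y)$ lie on a hypersurface of degree $O(1)$, independently of $j$. As $z$ is dominant, its inverse image does not contain $V$. This proves the assertion, and hence Proposition~\ref{P.core}. \qed

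\section{Possible generalisations and applications}

\begin{rem}[\textit{Unbounded height}]
We do not remove the dependence on $H$. The weight $w(S)$ has to grow linearly with $H$, and the argument does not decide whether any curve of genus at least two with an abelian point has only finitely many. Some dependence on $H$ is unavoidable in general, since a hyperelliptic curve $y^2=f(x)$ over $K$ has infinitely many quadratic points.
\end{rem}

\begin{rem}[\textit{Other sets of bounded height}]
Theorem~\ref{T.main} applies to any set of bounded height. Examples are the preperiodic points of an endomorphism of $\P^n$ over $\Qb$ of degree at least two, the backward orbit of an algebraic point under such a map, and the torsion points of a projectively embedded abelian variety over $\Qb$. Each such set meets the curves of given degree and genus at least two in uniformly boundedly many $F$-rational points.
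\end{rem}

\begin{rem}[\textit{Higher dimensions}]
It is natural to expect that abelian points of bounded height are never Zariski dense on a variety of general type. We do not prove this. {\it Steps~(I), (III)} and {\it (IV)} make little use of the fact that the fibres are curves. However, {\it Step~(II)} rests on the positivity of the cotangent bundle along the fibres, which a variety of general type need not have.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AD} F. Amoroso and R. Dvornicich, \textit{A lower bound for the height in abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem{AZ} F. Amoroso and U. Zannier, \textit{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{29} (2000), 711--727.

\bibitem{BS} M. Baker and J. H. Silverman, \textit{A lower bound for the canonical height on abelian varieties over abelian extensions}, Math. Res. Lett. \textbf{11} (2004), 377--396.

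\bibitem{Bal} F. Balla\"y, \textit{Successive minima and asymptotic slopes in Arakelov geometry}, Compos. Math. \textbf{157} (2021), 1302--1339.

\bibitem{BMZ} E. Bombieri, D. Masser and U. Zannier, \textit{Intersecting a curve with algebraic subgroups of multiplicative groups}, Int. Math. Res. Not. (1999), 1119--1140.

\bibitem{BZ} E. Bombieri and U. Zannier, \textit{A note on heights in certain infinite extensions of $\Q$}, Rend. Mat. Acc. Lincei \textbf{12} (2001), 5--14.

\bibitem{Bui} A. Buium, \textit{Geometry of $p$-jets}, Duke Math. J. \textbf{82} (1996), 349--367.

\bibitem{CHM} L. Caporaso, J. Harris and B. Mazur, \textit{Uniformity of rational points}, J. Amer. Math. Soc. \textbf{10} (1997), 1--35.

\bibitem{DGH} V. Dimitrov, Z. Gao and P. Habegger, \textit{Uniformity in Mordell--Lang for curves}, Ann. of Math. \textbf{194} (2021), 237--298.

\bibitem{DZ} R. Dvornicich and U. Zannier, \textit{Cyclotomic Diophantine problems}, Duke Math. J. \textbf{139} (2007), 527--554.

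\bibitem{Fal} G. Faltings, \textit{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{FP} A. Ferraguti and C. Pagano, \textit{$K^{\rm ab}$ has the Bogomolov property for canonical heights}, arXiv:2609.24938.

\bibitem{Har} R. Hartshorne, \textit{Ample vector bundles on curves}, Nagoya Math. J. \textbf{43} (1971), 73--89.

\bibitem{Iko} H. Ikoma, \textit{On the concavity of the arithmetic volumes}, Int. Math. Res. Not. (2015); numbering as in arXiv:1310.8424.

\bibitem{Kuh} L. K\"uhne, \textit{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem{Mor} A. Moriwaki, \textit{Hodge index theorem for arithmetic cycles of codimension one}, Math. Res. Lett. \textbf{3} (1996), 173--183.

\bibitem{OSSZ} A. Ostafe, M. Sha, I. E. Shparlinski and U. Zannier, \textit{On abelian multiplicatively dependent points on a curve in a torus}, Q. J. Math. \textbf{69} (2018), 391--401.

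\bibitem{Pac} P. L. Pacelli, \textit{Uniform boundedness for rational points}, Duke Math. J. \textbf{88} (1997), 77--102.

\bibitem{QY} B. Qu and H. Yin, \textit{Arithmetic Demailly approximation theorem}, arXiv:2208.13230.

\bibitem{Ray} M. Raynaud, \textit{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. \textbf{71} (1983), 207--233.

\bibitem{Sil} J. H. Silverman, \textit{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. \textbf{342} (1983), 197--211.

\bibitem{Sza} M. Szachniewicz, \textit{Existential closedness of $\Qb$ as a globally valued field via Arakelov geometry}, arXiv:2306.06275.

\bibitem{Wal} M. Waldschmidt, \textit{Propri\'et\'es arithm\'etiques de fonctions de plusieurs variables (II)}, S\'eminaire Pierre Lelong (Analyse) 1975/76, Lecture Notes in Math. \textbf{578}, Springer, 1977, 108--135.

\bibitem{Yua} X. Yuan, \textit{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

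\bibitem{YZ} X. Yuan and S.-W. Zhang, \textit{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. \textbf{367} (2017), 1123--1171.

\end{thebibliography}

\end{document}
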